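\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\M{\mathcal{M}}
\def\R{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\EE{\mathbb{E}}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Extensions of circle geometries]{Extensions of circle geometries and\\ sharply $5$-transitive sets}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Sharply $t$-transitive sets of permutations are the analogues of Steiner systems in the symmetric group. They are subject to no divisibility conditions. We prove that for $t\ge 5$ there are nevertheless only finitely many such sets of degree $v\ge t+3$. For groups, this is a theorem of Jordan from 1872.

The proof treats a sharply transitive set as a repeated extension of an affine plane and counts common tangents of ovals belonging to different extensions. For $t\ge 7$ it gives the explicit bound $v\le t+125$. The case $t=4$ remains open.
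\end{abstract}

\maketitle

\section{Introduction}

How often a design can be extended is one of the oldest questions about Steiner systems. Kiermaier, Kr\v{c}adinac, and Wassermann~\cite{KKW25} found an $S(3,6,42)$ by extending a $2$-design. For each small parameter set of a Steiner $3$-design, they also tabulated bounds on the largest strength $t_{\max}$ that extensions can reach. Nearly all of their upper bounds come from divisibility. For fixed $t$ and $k$ and large~$v$, nothing else obstructs an $S(t,k,v)$~\cite{PK14,GKLO23}.

Other obstructions are most likely to appear when the blocks are as large as possible, that is, among the extensions of affine planes. An affine plane of order~$n$ extends to a Steiner $3$-design in the form of an inversive plane $S(3,n+1,n^2+1)$. A further extension requires that $n+2$ divides~$60$; see~\cite{PD68}. Thus arithmetic settles the question for large~$n$ before any geometry is used. In this paper we study the companion family of Minkowski planes, for which divisibility gives no bound at all.

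A set $G$ of permutations of $\{1,\ldots,v\}$ is \emph{sharply $t$-transitive} of \emph{degree}~$v$ if every $t$-tuple of distinct symbols is mapped to every such $t$-tuple by exactly one element of~$G$. The set need not be a group. We call the cells of the $v\times v$ grid \emph{points}, and the graphs of the elements of~$G$ \emph{blocks}. Points are \emph{independent} if no two of them share a row or a column. The definition then reads like that of a Steiner system: any $t$ independent points lie in exactly one block. To form the \emph{derived design} at a point, we keep the blocks through it and delete its row and column. The result is sharply $(t-1)$-transitive, and the \emph{order}
$$n=v-t+2$$
does not change. For $t=2$, the blocks, rows, and columns are the lines of an affine plane of order~$n$. For $t=3$, the structure is called a \emph{Minkowski plane} and its blocks are called \emph{circles}.

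Jordan~\cite{CJ72} proved that the only sharply $t$-transitive groups with $t\ge4$ are the symmetric groups, the alternating groups, and the Mathieu groups $M_{11}$ and~$M_{12}$. Whether sets can do better is a long-standing question. It amounts to asking when a permutation code attains the Singleton bound~\cite{BCD79}. If every $t$-tuple is to be mapped to every other one by $\lambda$ elements, with $\lambda$ a suitable power of~$v$ in size, then such sets do exist~\cite{KLP17}.

Our main result is that sharply $5$-transitive sets of large degree do not exist (Theorem~\ref{main}). No automorphisms are assumed, and nothing is assumed about the derived planes. We do not obtain the full analogue of Jordan's theorem: the method does not settle $t=4$, and it leaves finitely many undecided parameters for $t\ge5$.

In Section~\ref{sec2}, we review the known results, state the theorems, and dispose of even orders. In Section~\ref{sec3}, we compare two extensions of the same affine plane of odd order. We obtain an exact formula for the common tangents of their ovals (Theorem~\ref{budget}), from which the explicit bound for $t\ge7$ follows by counting. Finally, in Section~\ref{sec4}, we treat $t=5$. There the count is asymptotically tight, and an eigenvalue argument excludes the case of equality.

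\section{A table of orders}\label{sec2}

Let $t_{\max}$ be the largest $t$ for which a sharply $t$-transitive set of order~$n$ exists. Table~\ref{tab1} lists bounds on~$t_{\max}$. An entry `$1$ or $3$' stands for $3$ if $n$ is a prime power and for $1$ otherwise.

\begin{table}[t]
\begin{tabular}{cccl}
\hline
$n$ & $t_{\max}\ge$ & $t_{\max}\le$ & Comments\\
\hline
$2,3$ & $\infty$ & $\infty$ & Symmetric groups\\
$4$ & $\infty$ & $\infty$ & Alternating groups\\
$5,7$ & $3$ & $3$ & $\PGL(2,n)$\\
$9$ & $5$ & finite & $M_{12}$\\
even, $\ge6$ & $1$ or $3$ & $3$ & \cite{WH74,NP74}\\
odd, $11,\ldots,127$ & $1$ or $3$ & finite & Inequality~\eqref{pack}\\
odd, $\ge129$ & $1$ or $3$ & $6$ & Theorem~\ref{seven}\\
odd, large & $1$ or $3$ & $4$ & Theorem~\ref{main}\\
\hline
\end{tabular}
\vskip 4mm
\caption{Sharply transitive sets of order $n$.}\label{tab1}
\end{table}

Orders for which there is no projective plane, such as those excluded by Bruck and Ryser~\cite{BR49}, have $t_{\max}=1$. The other earlier results for large odd orders that we know of involve a group or a closure property. Lorimer~\cite{PL73}, O'Nan~\cite{MO85}, and M\"uller and Nagy~\cite{MN11} ruled out sharply transitive subsets of various permutation groups. The last paper uses a counting argument modulo a prime, and covers sharply $2$-transitive subsets of $A_v$ for $v\equiv2,3\pmod4$. Bonisoli and Quattrocchi~\cite{BQ00} proved that a sharply $t$-transitive set with $t\ge4$ is a group if it contains the identity and is closed under inversion. The last two rows of the table are the results of this paper.

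\begin{theorem}\label{main}
There is no sharply $5$-transitive set of sufficiently large degree. Consequently, there are only finitely many sharply $t$-transitive sets with $t\ge5$ and degree $v\ge t+3$.
\end{theorem}

\begin{theorem}\label{seven}
A sharply $t$-transitive set with $t\ge7$ has degree at most $t+125$.
\end{theorem}

The second sentence of Theorem~\ref{main} follows from the first by a standard packing argument. Taking derived designs shows that $v-t$ is bounded. Two elements of $G$ differ in at least $v-t+1\ge4$ positions. Hence the sets $\{g,\,g\circ(1\,2),\ldots,g\circ(1\,v)\}$ with $g\in G$ are disjoint. Since $|G|=v!/(v-t)!$, we get
\begin{equation}\label{pack}
v\le (v-t)!.
\end{equation}

We now introduce the geometric setting. Let $\M$ be a Minkowski plane of order~$n$. It has $n^3-n$ circles, any two of which share at most two points. Two circles are \emph{tangent} if they share exactly one point. For a point~$p$, let $\Pi_p$ be the projective closure of the derived plane at~$p$. Its affine points are the points independent of~$p$. The circles through $p$ will be called its \emph{proper lines}, as opposed to the rows, the columns, and the line at infinity.

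A circle $C$ not through $p$ has one point in the row of~$p$, one in the column of~$p$, and $n-1$ affine points. The affine points and the two points at infinity of the rows and the columns form an \emph{oval} of~$\Pi_p$, that is, a set of $n+1$ points with no three collinear. An oval has a unique tangent at each of its points. At the $n-1$ affine points, the tangents are the circles through $p$ tangent to~$C$. The other two tangents are called \emph{asymptotes}. They are the column through the point of $C$ in the row of~$p$, and the row through the point of $C$ in the column of~$p$.

An \emph{extension} of a sharply $2$-transitive set with plane $\Pi$ is a Minkowski plane $\M$ with a point $x$ such that $\Pi_x=\Pi$. By the \emph{ovals of}~$\M$ we mean the ovals of $\Pi$ arising from the circles not through~$x$. We call two extensions \emph{compatible} if an oval of one and an oval of the other never share more than three affine points.

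Let $G$ be sharply $t$-transitive, and let $x_1,\ldots,x_{t-2}$ be independent points. Deriving at all of them gives a plane~$\Pi$. Deriving at all of them except $x_i$ gives an extension $(\M_i,x_i)$ of~$\Pi$. For $i\ne j$, an oval of $\M_i$ and an oval of $\M_j$ come from distinct blocks that already share $t-4$ of the chosen points. Thus \emph{$\Pi$ has $t-2$ pairwise compatible extensions}.

By a theorem of Heise~\cite{WH74} and Percsy~\cite{NP74}, a Minkowski plane of even order $n$ is isomorphic to the one given by $\PGL(2,n)$. Its derived planes are Desarguesian, and its ovals are all the nondegenerate conics through the two points at infinity. Hence any two extensions have the same ovals, and compatibility forces $n-1\le3$. The same reasoning applies to $n=5$ and $n=7$, where the plane is unique and every oval is a conic~\cite{PD68}. From now on, \emph{$n$ is odd}.

\section{Compatible extensions of a plane}\label{sec3}

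We use two classical facts about projective planes of odd order. The first is Qvist's theorem~\cite{BQ52}: a point off an oval lies on $0$ or $2$ of its tangents. The second concerns two ovals $O$ and~$O'$. Summing over all lines~$L$ gives
$$\sum_L |L\cap O|\,|L\cap O'|=(n+1)^2+n\,|O\cap O'|.$$
So the number $c(O,O')$ of common tangents satisfies
\begin{equation}\label{parity}
c(O,O')\equiv |O\cap O'|\pmod 2.
\end{equation}
Counts of tangent circles of this kind are familiar from Laguerre planes of odd order; see~\cite{PT76}.

For distinct circles $C$ and $C'$, let $\tau(C,C')$ be the number of circles tangent to both. For $p\notin C\cup C'$, let $u(p;C,C')$ be the number of these that pass through~$p$.

\begin{lemma}\label{circles}
Let $C$ and $C'$ be distinct circles of a Minkowski plane of odd order~$n$.
\begin{enumerate}
\item[(a)] We have $\tau(C,C')\le 2n+2$. If $C$ and $C'$ are tangent at~$x$, then exactly $n$ of their common tangent circles avoid~$x$.
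\item[(b)] We have $u(p;C,C')\equiv|C\cap C'|\pmod2$.
\item[(c)] We have $\sum_p u(p;C,C')^2=O(n^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z\in C$, the circle $C$ and the $n-1$ circles tangent to it at~$z$ form a parallel class of~$\Pi_z$. If $z\notin C'$, then $0$ or $2$ members of this class are tangent to~$C'$, by Qvist's theorem. When $C$ itself is one of them, there is exactly one other. If $z\in C'$, the class contains a common tangent circle only if $C$ and $C'$ are tangent at~$z$, and then it contains $n-2$ of them. This proves~(a).

For (b), apply~\eqref{parity} in~$\Pi_p$. The two ovals share two points at infinity. Each point of $C\cap C'$ gives either a common affine point or a common asymptote. Part (c) follows from (a), since a circle has $n+1$ points and two circles share at most two.
\end{proof}

Let $y$ be an affine point of~$\Pi$. We call a line \emph{principal at~$y$} if it is a column not through~$y$, a row not through~$y$, or a proper line through~$y$. There are $n-1$ principal lines of each of these three \emph{kinds}. An oval through $y$ has exactly one principal tangent of each kind.

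\begin{lemma}\label{ovals}
Let $(\M,x)$ be an extension of~$\Pi$, let $y$ be an affine point, and let $F$ and $F'$ be distinct proper lines not through~$y$.
\begin{enumerate}
\item[(a)] There are $n^2(n-1)$ ovals, of which $n(n-1)$ are tangent to $F$ and $(n-1)^2$ pass through~$y$. Among those through~$y$, exactly $n-1$ have a given principal tangent, exactly one has two given principal tangents of different kinds, and exactly $n-2$ are tangent to~$F$.
\item[(b)] For $T$ principal at~$y$, let $w(y,T,F)$ be the number of ovals through $y$ tangent to $T$ and~$F$. Then $w(y,T,F)=1$ if $T$ is the column meeting $F$ in the row of~$y$, the row meeting $F$ in the column of~$y$, or the line through $y$ parallel to~$F$. Otherwise $w(y,T,F)\in\{0,2\}$.
\item[(c)] At most two ovals with given asymptotes are tangent to~$F$.
\item[(d)] The number of ovals through $y$ tangent to $F$ and $F'$ is even.
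\item[(e)] If $F$ and $F'$ are parallel, then $n$ ovals are tangent to both. Each row and each column is an asymptote of exactly one of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Prescribing an asymptote means prescribing a point $q\ne x$ of the circle in the row or the column of~$x$. The ovals through $y$ are the proper lines of $\Pi_y$ that avoid~$x$. Those with a given principal tangent $T$ are the ones through a certain point $q_T$ of~$\Pi_y$. For a row or a column~$T$ this is the point $q$ just described, and for a proper line $T$ it is the point at infinity of $T$ in~$\Pi_y$.

In $\Pi_y$, the circle $F$ is an oval through~$x$, and it avoids~$q_T$. It has $n-1$ proper tangents, one of which passes through~$x$. These remarks give the counts through $y$ in~(a). Also, $n-1$ ovals touch $F$ at each of its $n$ affine points, and $n(n-1)$ of the $n^3-n$ circles contain~$x$.

Part (b) is Qvist's theorem at~$q_T$. The three exceptions occur when one of the two tangents through $q_T$ is an asymptote of $F$ in $\Pi_y$ or is the tangent at~$x$. Part (c) is Qvist's theorem in~$\Pi_q$, where $q$ is one of the two prescribed points.

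Part (d) follows from Lemma~\ref{circles}(b). If $F$ and $F'$ are not parallel, they share two points of~$\M$, and no common tangent circle contains~$x$. If they are parallel, they share only~$x$, and exactly one common tangent circle contains both $x$ and~$y$.

In (e), the number $n$ comes from Lemma~\ref{circles}(a). By Lemma~\ref{circles}(b), each of the $n$ points $q\ne x$ in the row of $x$ lies on an odd number of these $n$ circles, and hence on exactly one. The same holds for the column of~$x$.
\end{proof}

The following identity is the basis of everything else. Two ovals of compatible extensions that meet in an affine point usually meet in an odd number of points, and then they must have a common tangent. This uses up almost all the common tangents there are.

\begin{theorem}\label{budget}
Let $(\M,x)$ and $(\M',x')$ be compatible extensions, let $B$ be an oval of~$\M$, and let $y$ be an affine point of~$B$. Then
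\begin{equation}\label{eqbudget}
\sum_{B'} \left\lfloor \frac{c(B,B')}2\right\rfloor=n-1,
\end{equation}
where $B'$ runs through the ovals of $\M'$ containing~$y$. Moreover, $c(B,B')$ is even for at most two of the ovals $B'$ with a given principal tangent at~$y$.
\end{theorem}

\begin{proof}
The oval $B$ has three principal tangents and $n-2$ others. By Lemma~\ref{ovals}(a) applied to~$\M'$,
$$\sum_{B'}c(B,B')=3(n-1)+(n-2)^2=n^2-n+1.$$
By~\eqref{parity} and compatibility, $c(B,B')$ is even precisely when $B$ and $B'$ share exactly two affine points.

Consider the derived plane of $\M'$ at~$y$. Take the $n-2$ other affine points of~$B$, the point~$x'$, and the points at infinity of the rows and the columns. No three of these are collinear. Indeed, a circle of $\M'$ through $y$ contains at most two further affine points of~$B$, and at most one if it passes through~$x'$. So they form an oval. The $B'$ with even $c(B,B')$ are its tangents at the $n-2$ points of~$B$. At most two of them pass through any point~$q_T$, which proves the last assertion.

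The number of $B'$ with odd $c(B,B')$ is therefore $(n-1)^2-(n-2)=n^2-3n+3$. Subtracting this from $n^2-n+1$ and dividing by two gives~\eqref{eqbudget}.
\end{proof}

From now on we write $N=n^2(n-1)^2$. This is the number of pairs $(B,y)$ as in Theorem~\ref{budget}. It is also the number of pairs $(F,y)$ of a proper line and an affine point off it.

\begin{proof}[Proof of Theorem~\ref{seven}]
We have five pairwise compatible extensions $\M_1,\ldots,\M_5$ and must show that $n\le127$. Consider all tuples $(i,j,B,B',y)$ in which $i\ne j$, the ovals $B$ and $B'$ belong to $\M_i$ and $\M_j$, and $y$ is an affine point of both. Let $m$ be the number of their common proper tangents not through~$y$, and let $\pi$ be the number of ordered pairs of parallel lines among these. Qvist's theorem shows that $\pi$ is an even number not exceeding~$m$. Let $\alpha$ and $\beta$ be the indicators of a common column asymptote and a common row asymptote. Checking the four values of $(\alpha,\beta)$, we find
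\begin{equation}\label{pointwise}
2\lfloor c(B,B')/2\rfloor\ge \alpha m+\beta m-\alpha\beta m+\pi-\alpha\pi-\beta\pi.
\end{equation}
By~\eqref{eqbudget}, the left side sums to $40(n-1)N$. We estimate the terms on the right.

Fix $(F,y)$, and let $w_i$ be the function of Lemma~\ref{ovals}(b) for~$\M_i$. For one column $T$, all the $w_i(y,T,F)$ equal~$1$. For each of the other $n-2$ principal columns, let $k_T$ of them equal~$2$. Then $\sum k_T=5(n-3)/2$. Since $k(k-1)\ge4k-6$ for all integers~$k$,
$$\sum_T\sum_{i\ne j}w_iw_j=20+4\sum_Tk_T(k_T-1)\ge16n-52.$$
Hence $\sum\alpha m\ge(16n-52)N$, and the same holds for $\sum\beta m$.

To bound $\sum\alpha\beta m$, choose $(i,j)$, the common tangent~$F$, the ovals $B$ and~$B'$, and then~$y$. Lemma~\ref{ovals}(a),(c) gives at most $20\cdot n(n-1)\cdot n(n-1)\cdot2\cdot3=120N$ choices.

There are $N/n$ ordered pairs of parallel proper lines. By Lemma~\ref{ovals}(e), each of $\sum\alpha\pi$ and $\sum\beta\pi$ is at most $(N/n)\cdot20\cdot n\cdot3=60N$. Now fix such a pair. For each of the $n(n-2)$ affine points $y$ off both lines, let $U_i$ be the number of ovals of $\M_i$ through $y$ tangent to both. There are $n$ such ovals in all, any two sharing at most two affine points. So
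$$\sum_yU_i=n(n-3),\qquad \sum_yU_i^2\le n(n-3)+2n(n-1).$$
The sum $U=\sum_iU_i$ is even, so $U^2\ge10U-24$. It follows that
$$\sum_y\sum_{i\ne j}U_iU_j\ge50n(n-3)-24n(n-2)-5(3n^2-5n)=11n^2-77n.$$
Thus $\sum\pi\ge(11n-77)N$. Altogether,~\eqref{pointwise} gives
$$40(n-1)\ge2(16n-52)-120+(11n-77)-120,$$
which is $n\le127$.
\end{proof}

\section{Extending to strength five}\label{sec4}

Suppose that sharply $5$-transitive sets exist for arbitrarily large odd orders~$n$. All asymptotic notation refers to $n\to\infty$ along such orders. We choose a triple $(x_1,x_2,x_3)$ of independent points uniformly at random and call it the \emph{frame}. It gives a plane $\Pi$ with three compatible extensions $(\M_i,x_i)$. Given the two points defining~$\M_i$, the point $x_i$ is uniformly distributed in~$\M_i$. So averaging over frames includes averaging over the base point of a Minkowski plane. We shall use this several times.

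We also choose a uniformly random ordered pair $(F,F')$ of non-parallel proper lines of~$\Pi$, and a uniformly random affine point $y$ off both. The symbol $\EE$ denotes expectation over all these choices. Computing in~$\M_i$, we put
$$\kappa_i=\tau(F,F')/n,\qquad u_i=u(y;F,F'),\qquad \sigma=\EE(\kappa_i-1)^2.$$
By symmetry, $\sigma$ does not depend on~$i$. Each of the $n^2(n-1)$ ovals has $n^2+O(n)$ ordered pairs of non-parallel proper tangents, and $n-3$ affine points off each pair. Hence
\begin{equation}\label{means}
\EE\kappa_i=1+o(1),\qquad \EE u_i=1+o(1).
\end{equation}
We shall prove that $\sigma\le\frac18+o(1)$ and that $\sigma\ge\frac16-o(1)$.

With only three extensions, we need all three kinds of principal tangents. An oval that shares two of them with $B$ is then counted twice. The next l.\ compensates for this.

\begin{lemma}\label{sets}
Let $\cS$ and $\R$ be multisets of subsets of a set of at most $n$ elements. Assume that any two elements lie together in an even number of members of $\cS\cup\R$, that each element lies in at most six members of~$\cS$, and that at most nine members of $\cS$ have odd size. Then the number of elements lying in an odd number of members of $\cS$ is at most
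$$\sum_{R\in\R}2\lfloor |R|/2\rfloor+O(n/\log n).$$
\end{lemma}

\begin{proof}
List the members of~$\cS$, first those of odd size and then the others in order of non-increasing size. Pad the list with empty sets. The total size is at most~$6n$. So for some $b=9\cdot7^j\le\sqrt n$, the members in positions $b+1,\ldots,7b$ have total size $O(n/\log n)$.

Each element has an incidence vector in $\mathbb{F}_2^b$ with respect to the first $b$ members. The sum of all these vectors is also the sum of at most $b$ of them. Delete the corresponding elements. The first $b$ members now have even size, and at most $6b$ of the others have odd size. The latter have total size $O(n/\log n)$, by the ordering.

Let $e$ be a remaining element that lies in an odd number of members of~$\cS$, all of which now have even size. The sum of $|L|-1$ over all members $L\ni e$ of $\cS\cup\R$ is even, by the assumption on pairs. The contribution of $\cS$ is odd. Hence $e$ lies in a member of $\R$ that now has even size. The total size of such members is at most $\sum2\lfloor|R|/2\rfloor$.
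\end{proof}

We write $z_+=\max(z,0)$.

\begin{lemma}\label{tight}
$\EE(\kappa_1+\kappa_2+\kappa_3-4)_+=o(1)$.
\end{lemma}

\begin{proof}
Fix the frame, indices $i\ne j$, an oval $B$ of~$\M_i$, and an affine point $y\in B$. Let $T_1,T_2,T_3$ be the column asymptote, the row asymptote, and the tangent at $y$ of~$B$. The elements in Lemma~\ref{sets} will be the $n-2$ other tangents of~$B$. Each oval $B'\ni y$ of $\M_j$ gives a subset, consisting of the elements tangent to~$B'$. We put this subset into $\cS$ if $B'$ is tangent to some~$T_a$, and into $\R$ otherwise.

The first two assumptions of Lemma~\ref{sets} hold by Lemma~\ref{ovals}(d),(b). For $a<b$, let $B_{ab}$ be the unique $B'$ tangent to $T_a$ and~$T_b$. Any other $B'$ that gives a member of $\cS$ of odd size has even $c(B,B')$. There are at most six of these, by Theorem~\ref{budget}. So the third assumption holds too.

For an element~$L$, let $d(L)$ be the number of members of $\cS$ containing it, and put
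$$z(L)=\sum_{a=1}^3w_j(y,T_a,L).$$
Then $d(L)\le z(L)\le6$, and $z(L)$ is even with $O(1)$ exceptions. Call $L$ \emph{bad} if it is tangent to~$B_{12}$, or if $B_{13}\ne B_{23}$ and $L$ is tangent to both. If $L$ is not bad, then $z(L)\le d(L)+1$. If in addition $z(L)$ is even, equality can hold only for odd~$d(L)$. A member of $\cS$ has size at most $c(B,B')-1\le2\lfloor c(B,B')/2\rfloor$. Therefore~\eqref{eqbudget} and Lemma~\ref{sets} give
\begin{equation}\label{stars}
\sum_Lz(L)\le2n+6\,\#\{\text{bad }L\}+O(n/\log n).
\end{equation}

We claim that the number of bad lines is $O(\sqrt n)$ on average over the frame and~$(B,y)$. Summed over~$(B,y)$, the number of elements tangent to $B_{12}$ is at most~$6N$. This is the count used for $\sum\alpha\beta m$ in Section~\ref{sec3}. If $B_{13}\ne B_{23}$, these are circles of $\M_j$ tangent at~$y$. They determine $y$, $T_1$, and~$T_3$, and hence~$B$. They have $u(x_j;B_{13},B_{23})$ common proper tangents. The plane $\M_j$ has $O(n^5)$ pairs of tangent circles. By Lemma~\ref{circles}(c), the sum of $u(x_j;C,C')^2$ over the tangent pairs avoiding $x_j$ is $O(n^5)$ on average over~$x_j$. By the Cauchy--Schwarz inequality, the sum of $u(x_j;B_{13},B_{23})$ over the at most $N$ pairs $(B,y)$ concerned is $O(n^{9/2})$ on average. This proves the claim.

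Now sum~\eqref{stars} over all $(i,j,B,y)$. On average, the right side is $12n^5+o(n^5)$. The left side is
$$\sum_{(y,T,L)}\ \sum_{i\ne j}w_i(y,T,L)\,w_j(y,T,L),$$
where $T$ is principal at $y$ and $L$ is a proper line not through~$y$. Fix $(y,L)$ and one of the three kinds. For the $n-2$ non-exceptional lines $T$ of that kind, put $W=\sum_iw_i\in\{0,2,4,6\}$. Then $\sum_TW=3(n-3)$ and
$$\sum_{i\ne j}w_iw_j=W^2-2W=4W-8+(W-2)(W-4).$$
The last term is nonnegative, and equals $8$ when $W=6$. Let $Y$ be the number of triples $(y,T,L)$ with $W=6$. The left side is then at least $3N(4n-20)+8Y$, and so $\EE Y=o(n^5)$.

Finally, sorting the ovals tangent to $F$ and $F'$ by the point where they touch~$F'$ gives $n\kappa_i=\sum_{y\in F'\setminus F}w_i(y,F',F)$, with $y$ affine. Thus the sum of $(\kappa_1+\kappa_2+\kappa_3-4)_+$ over the $(1+o(1))n^4$ pairs $(F,F')$ is at most $2Y/n$.
\end{proof}

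The functions $\kappa_i-1$ turn out to be close to positive semidefinite kernels of bounded rank. For such kernels, an upper bound on typical entries is also an upper bound on the diagonal.

\begin{lemma}\label{upper}
$\sigma\le\frac18+o(1)$.
\end{lemma}

\begin{proof}
Let $A$ be the adjacency matrix of the tangency graph on the $b=n^3-n$ circles of a Minkowski plane. The graph is regular of degree $n^2-1$. Each circle lies in $n+1$ of the parallel classes used in Lemma~\ref{circles}, and two distinct circles lie in one such class if they are tangent and in none otherwise. So $A+(n+1)I$ is a Gram matrix, and all eigenvalues of $A$ are at least $-(n+1)$. By Lemma~\ref{circles}(a), the trace of $A^3$ is $O(n^6)$. Writing the eigenvalues as $\theta n^2$, we conclude that
\begin{equation}\label{cubes}
\sum|\theta|^3=O(1).
\end{equation}

Take an orthogonal basis of eigenvectors $\varphi$ for the space orthogonal to the constants, each with mean square~$1$. For $C\ne C'$, the number $\tau(C,C')$ is an entry of~$A^2$. Hence
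\begin{equation}\label{expansion}
\tau(C,C')/n=1+\sum_\varphi\theta_\varphi^2\,\varphi(C)\varphi(C')+O(n^{-2}).
\end{equation}
For a fixed $\eta>0$, let $f^\eta(C)$ be the vector with entries $\theta_\varphi\varphi(C)$, taken over the $\varphi$ with $|\theta_\varphi|>\eta$. By~\eqref{cubes}, it has $O(\eta^{-3})$ entries. A row of $A^2$ has Euclidean norm $O(n^{5/2})$, so the equation $A^2\varphi=\theta_\varphi^2n^4\varphi$ gives $\varphi(C)=O(\theta_\varphi^{-2})$. Thus both the dimension and the norm of $f^\eta(C)$ are bounded in terms of $\eta$ alone.

The terms of~\eqref{expansion} with $|\theta_\varphi|\le\eta$ add up to a function of $(C,C')$ with mean square $\sum_{|\theta|\le\eta}\theta^4=O(\eta)$. Let $f_i^\eta$ be the function $f^\eta$ of~$\M_i$. Given~$\M_i$, the pair $(F,F')$ is a uniformly random pair of circles with two common points, and these make up a proportion $\frac12+o(1)$ of all pairs. Therefore
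\begin{equation}\label{approx}
\EE\bigl(\kappa_i-1-\langle f_i^\eta(F),f_i^\eta(F')\rangle\bigr)^2=O(\eta)+o(1).
\end{equation}

Let $h^\eta$ be the concatenation of $f_1^\eta$, $f_2^\eta$, and~$f_3^\eta$. We claim that, for fixed~$\eta$,
\begin{equation}\label{diag}
\EE\bigl(|h^\eta(F)|^2-1\bigr)_+=o(1).
\end{equation}
Take $0<\eta'<\eta$ and put $\rho(F,F')=(\langle h^{\eta'}(F),h^{\eta'}(F')\rangle-1)_+$. The $\kappa_i$ are bounded, so Lemma~\ref{tight} and~\eqref{approx} give $\EE\rho^2=O(\eta')+o(1)$. Since $\rho$ is bounded, this remains true if we also admit equal and parallel pairs of lines, as we do in this paragraph.

Let $\delta>0$. For each frame, partition the proper lines into at most $K=K(\eta,\delta)$ classes on which $h^\eta$ is nearly constant. We require that $|h^\eta|^2$ differs by at most $\delta$ from the squared norm of the mean of $h^\eta$ over the class. That squared norm does not exceed the corresponding quantity for~$h^{\eta'}$. This in turn is at most $1$ plus the mean of $\rho$ over all pairs from the class. Applying the Cauchy--Schwarz inequality within each class, and then over the classes and the frames, we bound the left side of~\eqref{diag} by
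$$\delta+(K\,\EE\rho^2)^{1/2}.$$
Letting first $n\to\infty$, then $\eta'\to0$, and then $\delta\to0$ proves~\eqref{diag}.

Put $g_i=|f_i^\eta(F)|^2$ and $\gamma=\EE g_i$. The line $F$ comes from a uniformly random block, and the frame is a uniformly random triple of distinct points of this block. Given the block and~$x_3$, the numbers $g_1$ and $g_2$ are values of one and the same bounded function at $x_2$ and at~$x_1$. Hence $\EE g_1g_2\ge\gamma^2-o(1)$, and likewise for $\EE g_1g_3$. By~\eqref{diag}, we have $\EE g_1(g_1+g_2+g_3)\le\gamma+o(1)$. Consequently,
$$\EE\langle f_1^\eta(F),f_1^\eta(F')\rangle^2\le\EE g_1^2\le\gamma-2\gamma^2+o(1)\le\tfrac18+o(1).$$
The lemma follows from~\eqref{approx} by letting $\eta\to0$.
\end{proof}

\begin{lemma}\label{moments}
We have $\EE u_i^2\le2+2\sigma+o(1)$, and $\EE u_iu_j\le3\sigma+o(1)$ for $i\ne j$.
\end{lemma}

\begin{proof}
In the plane~$\M_i$, consider all triples $(p,C,C')$ with $C\ne C'$ and $p\notin C\cup C'$, and write $u=u(p;C,C')$. A point lies on $n(n-1)$ circles, each of which is tangent to $n(n-1)$ circles avoiding that point. Thus $\sum u=(1+o(1))n^8$. Choosing first the two circles through~$p$, we also get
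$$\sum u(u-1)\le\sum_p\ \sum_{\substack{D\ne D'\\ p\in D\cap D'}}\tau(D,D')^2.$$
The average of the right side over $\M_i$ is $(\EE\kappa_i^2+o(1))n^8$, which equals $(1+\sigma+o(1))n^8$ by~\eqref{means}. By Lemma~\ref{circles}(c), the triples with $C$ tangent to $C'$ contribute only $O(n^7)$ to $\sum u^2$. For all other triples $u$ is even, by Lemma~\ref{circles}(b). So, on average,
\begin{equation}\label{excess}
\sum|u(u-2)|\le(\sigma+o(1))n^8.
\end{equation}
There are $(1+o(1))n^8$ choices of $(x_i,F,F',y)$ in~$\M_i$. A triple $(y,F,F')$ arises from at most two of them, because $x_i\in F\cap F'$. Hence $\EE u_i(u_i-2)\le2\sigma+o(1)$, which is the first assertion.

For the second, fix the frame. Call two ovals of the same extension \emph{close} if they have at least $n^{1/10}$ common proper tangents; in particular, each oval is close to itself. Call an oval $B$ of $\M_i$ and an oval $B'$ of $\M_j$ \emph{linked} if $c(B,B')>n^{9/10}$. For each pair $(F,F')$, let $\Gamma(F,F')$ be the bipartite graph of links between the ovals of $\M_i$ and of $\M_j$ that are tangent to both lines. Let $e$ be the total number of edges in all these graphs.

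The sum of $u_iu_j$ over $(F,F',y)$ counts tuples $(B,B',y,F,F')$ in which $y$ is a common point and $F,F'$ are common tangents of $B$ and~$B'$. If the ovals are not linked and $c=c(B,B')$, then $c(c-1)\le2n^{9/10}\lfloor c/2\rfloor$. By~\eqref{eqbudget}, such pairs account for at most $2n^{9/10}(n-1)N=o(n^6)$ tuples. Linked ovals share at most three affine points. Therefore
\begin{equation}\label{edges}
\sum_{F,F',y}u_iu_j\le3e+o(n^6).
\end{equation}

Let $P_i$ be the number of ordered pairs of close ovals of $\M_i$ among the vertices of $\Gamma(F,F')$, summed over all $(F,F')$. Two distinct ovals $C,C'$ of $\M_i$ have $u(x_i;C,C')$ common proper tangents. Pairs of equal ovals contribute $O(n^5)$ to~$P_i$. Averaging over $x_i$ and applying~\eqref{excess} to the triples with $u\ge n^{1/10}$, we get
\begin{equation}\label{closepairs}
\EE P_i\le(\sigma+o(1))n^6.
\end{equation}

It remains to compare $e$ with $P_i$ and~$P_j$. An oval $B'$ of $\M_j$ has fewer than $n^2$ ordered pairs of proper tangents, and each pair is tangent to at most $2n+2$ ovals of~$\M_i$. So $B'$ is linked to $O(n^3/n^{9/5})=O(n^{6/5})$ ovals. Consider the walks $B_1,B',B_2$ in the graphs $\Gamma(F,F')$ whose ends are not close. Given the three ovals, there are at most $n^{1/5}$ choices of $(F,F')$. The total number of these walks is thus $O(n^3\cdot n^{12/5}\cdot n^{1/5})=o(n^6)$.

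Give each walk $B_1,B',B_2$ the weight $1/\deg B_1$, where degrees are taken in the graph containing the walk. The walks with given ends in a given graph have total weight at most~$1$. Summing over the edges $BB'$ of all the graphs, we obtain
$$\sum\frac{\deg B'}{\deg B}\le P_i+o(n^6),\qquad\text{and likewise}\qquad\sum\frac{\deg B}{\deg B'}\le P_j+o(n^6).$$
Adding these gives $2e\le P_i+P_j+o(n^6)$. The second assertion now follows from~\eqref{edges} and~\eqref{closepairs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The number $U=u_1+u_2+u_3$ is even, so $U^2\ge6U-8$. By~\eqref{means} and Lemma~\ref{moments},
$$10-o(1)\le\EE U^2\le3(2+2\sigma)+6\cdot3\sigma+o(1).$$
Hence $\sigma\ge\frac16-o(1)$, contradicting Lemma~\ref{upper}. So the odd orders of sharply $5$-transitive sets are bounded. Even orders and the finiteness statement were dealt with in Section~\ref{sec2}.
\end{proof}

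We have not computed the degree beyond which Theorem~\ref{main} applies, and the proof would give a very large one. The only known example with $v\ge t+3$ and $t\ge5$ has degree~$12$. For $t=4$, a derived plane is only known to have two compatible extensions. Theorem~\ref{budget} still holds, but two extensions are not enough for the count in Lemma~\ref{tight}. A further source of common tangents seems to be needed to show that sharply $4$-transitive sets have bounded degree.

\end{document}
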